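\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\title[Intertwining operators at all non-critical levels]{Intertwining operators among generalized Verma modules for affine Lie algebras at all non-critical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ghat}{\widehat{\mathfrak{g}}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
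\newcommand{\bt}{\boxtimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\begin{abstract}
We determine the intertwining operators among three generalized Verma modules, induced from finite-dimensional modules, for any untwisted affine Lie algebra at any non-critical level. They correspond to homomorphisms between a quantum group Weyl module and a tensor product of two others, in a direction that depends on the sign of the shifted level. This removes the non-resonance hypothesis from McRae's description of these spaces. Along the way we prove the Kazhdan-Lusztig equivalence in all Lie types and at all negative rational shifted levels. The main new ingredient is a positivity property of the Knizhnik-Zamolodchikov equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper continues the study of intertwining operators among generalized Verma modules begun by McRae and Yang \cite{MY1} and McRae \cite{Mc1}. Let $\g$ be a finite-dimensional simple Lie algebra over $\C$, and let $\ell$ be a level for $\ghat$ such that the \emph{shifted level} $\kappa=\ell+h^\vee$ is non-zero. We write $V^\kappa(U)$ for the generalized Verma module induced from a $\g$-module $U$, and $V^\kappa(\lambda)$ when $U$ is the finite-dimensional irreducible module $L_\lambda$. These are weak modules for the vertex operator algebra $V^\kappa(0)$. The space of intertwining operators of type $\binom{W_3}{W_1\,W_2}$, in the sense of \cite{FHL}, is denoted $\mathcal{V}^{W_3}_{W_1\,W_2}$, and its dimension is the fusion rule $\mathcal{N}^{W_3}_{W_1\,W_2}$.

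Suppose $W_3$ is $\N$-graded with lowest conformal weight $h_3$. An intertwining operator $\Y$ of type $\binom{W_3}{V^\kappa(U_1)\,V^\kappa(U_2)}$ has a leading coefficient $\Y_{\mathrm{top}}\in\Hom_\g(U_1\otimes U_2,W_3(0))$. The main theorem of \cite{Mc1} says that $\Y\mapsto\Y_{\mathrm{top}}$ is bijective if $C_{U_1\otimes U_2}-2\kappa(h_3+N)$ is invertible for all positive integers $N$, where $C$ is the Casimir operator. At rational levels this non-resonance condition often fails, and then the theorem does not determine the fusion rule.

Here we give an answer which needs no such condition. Let $r^\vee$ be the lacing number of $\g$, let $\mathcal{C}_\zeta$ be the category of finite-dimensional weight modules for Lusztig's quantum group at $\zeta=e^{\pi\ii/(r^\vee\kappa)}$, and let $\Delta(\lambda)\in\mathcal{C}_\zeta$ be the Weyl module of highest weight $\lambda$.

\begin{theo}\label{thm:main}
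Let $\g$ be any simple Lie algebra, let $\kappa\neq 0$, and let $\lambda_1,\lambda_2,\lambda_3$ be dominant integral weights.
\begin{enumerate}
\item If $\kappa\notin\Q_{>0}$, there is a linear isomorphism
\[
\mathcal{V}^{V^\kappa(\lambda_3)}_{V^\kappa(\lambda_1)\,V^\kappa(\lambda_2)}\cong\Hom_{\mathcal{C}_\zeta}\big(\Delta(\lambda_1)\otimes\Delta(\lambda_2),\Delta(\lambda_3)\big),
\]
and $\Y_{\mathrm{top}}\neq0$ if and only if the homomorphism corresponding to $\Y$ is surjective.
\item If $\kappa\in\Q_{>0}$, there is a linear isomorphism
\[
\mathcal{V}^{V^\kappa(\lambda_3)}_{V^\kappa(\lambda_1)\,V^\kappa(\lambda_2)}\cong\Hom_{\mathcal{C}_\zeta}\big(\Delta(\lambda_3),\Delta(\lambda_1)\otimes\Delta(\lambda_2)\big),
\]
and $\Y_{\mathrm{top}}\neq0$ if and only if the homomorphism corresponding to $\Y$ is injective and its cokernel has a filtration by Weyl modules.
\end{enumerate}
\end{theo}

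Part (2) covers all non-negative integral and all admissible levels. One consequence is that the fusion rule is never smaller than $\dim\Hom_\g(L_{\lambda_1}\otimes L_{\lambda_2},L_{\lambda_3})$, even when the obstructions found in \cite{MY1,Mc1} are present. For $\mathfrak{sl}_2$ we obtain a closed formula, in which the value $2$ occurs.

To prove Theorem \ref{thm:main} without exceptions, we need the Kazhdan-Lusztig equivalence without exceptions. Let $KL^\kappa$ be the Kazhdan-Lusztig category with its vertex algebraic braided tensor structure \cite{Zh,Hu}.

\begin{theo}\label{thm:KL}
For every simple Lie algebra $\g$ and every $\kappa\in\Q_{<0}$, there is a braided tensor equivalence $KL^\kappa\rightarrow\mathcal{C}_\zeta$ sending each $V^\kappa(\lambda)$ to $\Delta(\lambda)$.
\end{theo}

For simply-laced $\g$ this is the theorem of Kazhdan and Lusztig \cite{KL}, apart from certain $\kappa$ with small numerator; see also \cite{EP}. In the other types, Lusztig \cite{Lu2} stated it for sufficiently large numerators. In those types it is a hypothesis in recent work of Liu and Wang \cite{LW}, who announce a proof when $-\kappa$ is an admissible shifted level. McRae \cite{Mc2} has recently presented a proof that $KL^\kappa$ is rigid for all $\g$ and all $\kappa\notin\Q_{\geq0}$; we do not use that result. Wherever Theorem \ref{thm:KL} was already known, Theorem \ref{thm:main}(1) is an immediate consequence and is not new.

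For $\kappa\in\Q_{>0}$, McRae and Yang \cite{MY2} related $KL^\kappa$ to quantum group tilting modules when $\g=\mathfrak{sl}_2$, and they asked what happens in higher rank. The idea of comparing $\kappa$ with $-\kappa$ appears in the work of Finkelberg \cite{Fi}, Arkhipov \cite{Ar}, and Soergel \cite{So}. It is used in \cite{Ga,Liu} to construct a derived equivalence at positive level, and in \cite{LW} to study modules for the simple quotient of $V^\kappa(0)$. To our knowledge, Theorem \ref{thm:main}(2) is new for every $\g$ of rank at least two.

The proof has three steps. First, we realize the tensor product of two generalized Verma modules as a direct summand of an explicit induced module. This shows that Arkhipov's duality preserves these tensor products, and so reduces positive levels to negative ones. Second, we deform a negative level and prove that one connection coefficient of the Knizhnik-Zamolodchikov (KZ) equation is non-zero. The reason is that for real $\kappa<0$ the equation preserves a cone of positive definite matrices. Third, we use this non-vanishing to extend the equivalence at generic level to the given level. The deformation and the functor in the last step are modelled on those of \cite{KL}.

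The theorem of \cite{Mc1} also allows infinite-dimensional $U_1$ and $U_2$. In that generality we prove Theorem \ref{thm:window}, which permits finitely many resonances and contains the theorem of \cite{Mc1}, but we do not obtain a quantum group formula.

The paper is organized as follows. Section \ref{sec:prelim} fixes notation. Section \ref{sec:construction} constructs the tensor product and proves the duality. Section \ref{sec:deform} treats the deformation and the KZ equation, and Section \ref{sec:quantum} proves Theorem \ref{thm:KL}. We prove Theorem \ref{thm:main} in Section \ref{sec:main} and work out the case $\g=\mathfrak{sl}_2$ in Section \ref{sec:sl2}.

\section{Affine Lie algebras and quantum groups}\label{sec:prelim}

Normalize the invariant form $\langle\cdot,\cdot\rangle$ on $\g$ by $\langle\alpha,\alpha\rangle=2$ for long roots. Let $\alpha_i$ and $\omega_i$ be the simple roots and fundamental weights, let $\rho=\sum_i\omega_i$, and define $\lambda^*$ by $L_{\lambda^*}=L_\lambda^*$. Choose an orthonormal basis $\{\gamma_j\}$ of $\g$ inside $\ii\mathfrak{k}$, where $\mathfrak{k}$ is a compact real form. The $\gamma_j$ then act on each $L_\lambda$ by Hermitian operators. Set $C=\sum_j\gamma_j^2$ and $\Omega=\sum_j\gamma_j\otimes\gamma_j$. Thus $C$ acts on $L_\lambda$ by $c_\lambda=\langle\lambda,\lambda+2\rho\rangle\geq0$.

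Write $\ghat=\ghat_-\oplus\g[t]\oplus\C\mathbf{k}$ with $\ghat_-=t^{-1}\g[t^{-1}]$, and $g(n)=g\otimes t^n$. For a $\g[t]$-module $N$, let $\Ind N$ be the induced $\ghat$-module of level $\kappa-h^\vee$. So $V^\kappa(U)=\Ind U$, where $t\g[t]$ kills $U$. The Sugawara operator is
\begin{equation}\label{L0}
L(0)=\frac{1}{2\kappa}\sum_j\gamma_j(0)^2+\frac{1}{\kappa}\sum_j\sum_{n>0}\gamma_j(-n)\gamma_j(n).
\end{equation}
In particular it acts by $C/2\kappa$ on $H(W)=W/\ghat_-W$.

A \emph{graded} module is a $\ghat$-module $W=\bigoplus_{d\in\C}W_d$ with $g(n)W_d\subseteq W_{d-n}$, whose degrees lie in finitely many sets $h+\N$. The operator $\Theta$ acting on $W_d$ by $L(0)-d$ is a $\ghat$-endomorphism, and it commutes with graded homomorphisms. We call $W$ \emph{conformally graded} if $\Theta$ is nilpotent. Homomorphisms between conformally graded modules automatically preserve degrees.

A \emph{Weyl flag} is a finite filtration by graded submodules whose quotients are modules $V^\kappa(\lambda)$, with arbitrary shifts of grading. A graded module has a Weyl flag if and only if it is graded free of finite rank over $U(\ghat_-)$. Indeed, a subspace of lowest degree in such a free module generates a generalized Verma submodule with free quotient. Consequently, modules with Weyl flags are closed under direct summands and kernels of surjections.

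\begin{theo}[\cite{Ar}; {\cite[Sections 1 and 2]{So}}]\label{thm:AS}
There is a linear anti-equivalence $\D$ from graded modules with Weyl flags at shifted level $\kappa$ to those at shifted level $-\kappa$, under which short exact sequences correspond. For every finite-dimensional graded $\g[t]$-module $N$, we have $\D(\Ind N)\cong\Ind N^*$, where $(N^*)_d=(N_{-d})^*$.
\end{theo}

Here $\D W$ is the graded dual of $S\otimes_{U(\ghat)}W$, where $S$ is the semi-regular bimodule. The last assertion holds because, by the construction of $S$, the module $S\otimes_{U(\ghat)}\Ind N$ is coinduced from $N$ at level $\ell+2h^\vee$.

For $\kappa\in\Q_{<0}$, the category $KL^\kappa$ consists of the finitely generated conformally graded modules with finite-dimensional homogeneous subspaces. Every non-zero subquotient has a vector of degree at most $0$ by \eqref{L0}, so these modules have finite length. The simple objects are the heads $L^\kappa(\lambda)$ of the $V^\kappa(\lambda)$. The remaining composition factors $L^\kappa(\mu)$ of $V^\kappa(\lambda)$ have $c_\mu<c_\lambda$ and $\lambda-\mu$ in the root lattice. So the classes $[V^\kappa(\lambda)]$ are a basis of the Grothendieck group, and $V^\kappa(\lambda)$ is irreducible if $\lambda$ is zero or minuscule.

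For quantum groups we follow \cite{Lu1}. Modules are graded by the weight lattice and carry actions of the divided powers $E_i^{(n)}$ and $F_i^{(n)}$. The braiding of $\mathcal{C}_\zeta$ is given by the $R$-matrix, with $\zeta^a=e^{\pi\ii a/(r^\vee\kappa)}$ for $a\in\Q$. The bar involution and the quasi-$R$-matrix give a tensor equivalence $\mathcal{C}_\zeta\simeq\mathcal{C}_{\zeta^{-1}}$ which preserves Weyl modules and reverses the braiding. For $\kappa\in\Q$, let $l_i$ be the order of $e^{\pi\ii\langle\alpha_i,\alpha_i\rangle/\kappa}$, and set $\sigma_0=\sum_i(l_i-1)\omega_i$.

\begin{theo}[\cite{Ne}]\label{thm:St}
At a root of unity $\zeta$ of any order, the simple module $\mathrm{St}$ of highest weight $\sigma_0$ is projective and injective in $\mathcal{C}_\zeta$.
\end{theo}

In particular $\mathrm{St}=\Delta(\sigma_0)$, and the tensor product of any module with $\mathrm{St}$ or $\mathrm{St}^*$ is projective and injective.

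\section{Construction of intertwining operators}\label{sec:construction}

Let $U_1$ and $U_2$ be $\g$-modules, possibly infinite dimensional, on which $C$ acts by scalars $2\kappa h_1$ and $2\kappa h_2$. For a conformally graded module $W$, let $I(W)$ be the space of families of linear maps $\Y_d:U_1\otimes U_2\rightarrow W_d$, $d\in\C$, such that
\[
g(n)\Y_d(u_1\otimes u_2)=\Y_{d-n}(gu_1\otimes u_2)+\delta_{n,0}\Y_d(u_1\otimes gu_2)\qquad(g\in\g,\ n\geq0).
\]
When $L(0)$ is semisimple on $W$, \cite[Theorem 6.2]{MY1} (see also \cite[Section 3]{Mc1}) says that the expansion $\Y(u_1,x)u_2=\sum_d\Y_d(u_1\otimes u_2)x^{d-h_1-h_2}$ defines an isomorphism
\begin{equation}\label{VI}
\mathcal{V}^W_{V^\kappa(U_1)\,V^\kappa(U_2)}\cong I(W).
\end{equation}

For $h\in\C$ and $b\in\N\cup\{\infty\}$, define a graded $\g[t]$-module
\[
N_{h,b}=N_{h,b}(U_1,U_2)=\bigoplus_{m=0}^b(U_1\otimes U_2)t^{-m},
\]
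with the $m$th summand in degree $h+m$, by
\[
g(n)\cdot(u_1\otimes u_2)t^{-m}=(gu_1\otimes u_2)t^{n-m}+\delta_{n,0}(u_1\otimes gu_2)t^{-m}.
\]
Positive powers of $t$ are read as zero. Set $M_{h,b}=\Ind N_{h,b}$. The case $b=0$ of the next theorem recovers \cite[Theorem 3.9]{Mc1}.

\begin{theo}\label{thm:window}
Suppose $W$ is conformally graded with degrees in $h+\N$, and $C_{U_1\otimes U_2}-2\kappa(h+m)$ is invertible for all integers $m>b$, where $b\in\N$. Then restriction is an isomorphism from $I(W)$ to the space of graded $\g[t]$-homomorphisms $N_{h,b}\rightarrow W$.
\end{theo}
\begin{proof}
The two spaces consist of the graded $\ghat$-homomorphisms to $W$ from $M_{h,\infty}$ and from $M_{h,b}$, respectively. On $M_{h,m}/M_{h,m-1}\cong V^\kappa(U_1\otimes U_2)$, the endomorphism $\Theta$ is induced by $C_{U_1\otimes U_2}/2\kappa-h-m$. Thus $\Theta$ is bijective on $M_{h,\infty}/M_{h,b}$. By the snake lemma,
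\[
M_{h,b}/\Theta^kM_{h,b}\cong M_{h,\infty}/\Theta^kM_{h,\infty}
\]
for every $k$. If $\Theta^kW=0$, all graded homomorphisms to $W$ factor through these quotients.
\end{proof}

From now on $U_1=L_{\lambda_1}$ and $U_2=L_{\lambda_2}$ are finite dimensional. At negative level, the Weyl flag in the next theorem goes back to \cite{KL}.

\begin{theo}\label{thm:T}
For every $\kappa\neq0$ there is a conformally graded module $T=T^\kappa(\lambda_1,\lambda_2)$ with the following properties.
\begin{enumerate}
\item $I(W)\cong\Hom(T,W)$ for every conformally graded $W$. The homomorphism corresponding to $(\Y_d)$ has image $U(\ghat_-)\sum_d\mathrm{Im}\,\Y_d$.
\item $T$ has a Weyl flag in which $V^\kappa(\nu)$ occurs $\dim\Hom_\g(L_{\lambda_1}\otimes L_{\lambda_2},L_\nu)$ times.
\item $\D\,T^\kappa(\lambda_1,\lambda_2)\cong T^{-\kappa}(\lambda_1^*,\lambda_2^*)$.
\end{enumerate}
\end{theo}
\begin{proof}
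For finite $b$, the module $M_{h,b}$ has a Weyl flag with one factor $V^\kappa(\nu)$ for each summand $L_\nu$ of $U_1\otimes U_2$ and each $0\leq m\leq b$. On this factor $\Theta$ is the scalar $c_\nu/2\kappa-h-m$. So $M_{h,b}=M_{h,b}^0\oplus M_{h,b}^1$, where $\Theta$ is nilpotent on the first summand and invertible on the second. The flag factors of $M^0_{h,b}$ are those with $c_\nu/2\kappa=h+m$.

For each coset in $\C/\Z$ containing an eigenvalue of $C_{U_1\otimes U_2}/2\kappa$, choose $h$ and $b$ so that $\{h,\ldots,h+b\}$ contains all eigenvalues in that coset. Let $T$ be the direct sum of the resulting modules $M_{h,b}^0$. Then (2) holds. The natural inclusion $M_{h,b}\rightarrow M_{h,b+1}$ and surjection $M_{h-1,b+1}\rightarrow M_{h,b}$ induce isomorphisms on the summands $M^0$, so $T$ does not depend on the choices.

Given $W$, we may therefore decrease each $h$ until $h+\N$ contains all degrees of $W$ in its coset. Then (1) follows from Theorem \ref{thm:window}, since graded homomorphisms to $W$ vanish on $M^1_{h,b}$. Cosets containing no eigenvalue contribute nothing, for the same reason.

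For (3), pairing $t^{-m}$ with $t^{m-b}$ gives $N_{h,b}(U_1,U_2)^*\cong N_{-h-b,b}(U_1^*,U_2^*)$. So $\D M_{h,b}\cong\Ind N_{-h-b,b}(U_1^*,U_2^*)$ at shifted level $-\kappa$. Also, $\D$ takes $V^\kappa(\nu)$ generated in degree $d$ to $V^{-\kappa}(\nu^*)$ generated in degree $-d$, so it changes the sign of $\Theta$ on each flag factor. Hence $\D M^0_{h,b}$ is the generalized kernel of $\Theta$ on $\D M_{h,b}$. Finally, $\{-h-b,\ldots,-h\}$ contains all eigenvalues of $-C_{U_1^*\otimes U_2^*}/2\kappa$ in its coset.
\end{proof}

\section{Deformation of a negative level}\label{sec:deform}

In this section and the next, $\kappa\in\Q_{<0}$. Set $R=\C[[\epsilon]]$, $K=\C((\epsilon))$, and $\hbar=\kappa^{-1}+\epsilon$. We consider $\ghat$-modules over $R$ and $K$ of shifted level $\hbar^{-1}$. Since $\hbar(c_\lambda-c_\mu)/2$ is never a non-zero integer, the generalized Verma modules $V_K(L_\lambda)$ over $K$ are irreducible, and all extensions between them split. Their finite direct sums form a semisimple category $\mathcal{D}$. We grade its objects by the constant terms of the eigenvalues of $L(0)$.

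A \emph{lattice} is a finitely generated $\ghat\otimes R$-submodule $X$ of an object of $\mathcal{D}$. We write $X_K$ for its $K$-span and $\overline{X}=X/\epsilon X$. Eigenvalues with different constant terms differ by units of $R$, so $L(0)$-stable $R$-submodules are graded. Thus a lattice is graded, with homogeneous subspaces free of finite rank over $R$. Conversely, a graded $\ghat\otimes R$-submodule $X$ with finitely generated homogeneous subspaces is a lattice, because $H(X)$ vanishes in positive degrees by \eqref{L0} and Nakayama's lemma. In particular the contragredient $X'=\bigoplus_d\Hom_R(X_d,R)$ of a lattice is a lattice.

Let $\mathcal{O}_R$ be the abelian category of quotients of lattices. Its objects killed by $\epsilon$ form $KL^\kappa$: any $W\in KL^\kappa$ is generated by a finite-dimensional graded $\g[t]$-submodule $N$, and is then a quotient of the lattice $\Ind(N\otimes R)$.

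Set $V_\lambda=\Ind(L_\lambda\otimes R)$ and $\nabla_\lambda=V_{\lambda^*}'$. A Weyl flag of a lattice is a filtration with quotients $V_\lambda$; it exists if and only if the lattice is graded free over $U(\ghat_-)\otimes R$. Dualizing the universal property of $V_{\lambda^*}$ gives
\begin{equation}\label{nabla}
\Hom(X,\nabla_\lambda)=\Hom_{\g\otimes R}(H(X),L_\lambda\otimes R).
\end{equation}
So $\Hom(\cdot,\nabla_\lambda)$ is exact on short exact sequences of lattices with Weyl flags. We identify $\nabla_\lambda$ with the largest lattice in $V_K(L_\lambda)$ whose lowest degree subspace is $L_\lambda\otimes R$. Then $V_\lambda\subseteq\nabla_\lambda$, with equality exactly when $V^\kappa(\lambda)$ is irreducible. In particular $V_0=\nabla_0$.

We recall the standard tensor structure at a shifted level $\hbar^{-1}$ with $\hbar\in\C\setminus\Q$; see \cite{EFK,HL,KL}. For finite-dimensional $U_1,U_2$, there is a unique intertwining operator $\Y$ of type $\binom{V(U_1\otimes U_2)}{V(U_1)\,V(U_2)}$ whose leading term on $U_1\otimes U_2$ is $x^{\hbar\Omega}$. It is universal, and the matrix coefficients of $\Y(\cdot,1)$ in Poincar\'e-Birkhoff-Witt bases are rational in $\hbar$. The $\End(U_1\otimes U_2\otimes U_3)$-valued KZ equation
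\begin{equation}\label{KZ}
G'(z)=\hbar\,G(z)\left(\frac{\Omega_{23}}{z}+\frac{\Omega_{12}}{z-1}\right),\qquad 0<z<1,
\end{equation}
has series solutions $G_0=z^{\hbar\Omega_{23}}(1+O(z))$ and $G_1=(1-z)^{\hbar\Omega_{12}}(1+O(1-z))$. Drinfeld's associator $\mathcal{A}$ is defined by $G_1=\mathcal{A}G_0$. The induced isomorphism of generalized Verma modules satisfies
\begin{equation}\label{assoc}
\mathcal{A}\,\Y(w_1,z_1)\Y(w_2,z_2)w_3=\Y(\Y(w_1,z_1-z_2)w_2,z_2)w_3
\end{equation}
for $z_1>z_2>z_1-z_2>0$. The braiding is given by skew-symmetry of intertwining operators, and is induced by $e^{\pi\ii\hbar\Omega}$ followed by the flip.

These data are meromorphic in $\hbar$, so expansion at $\kappa^{-1}$ makes $\mathcal{D}$ a braided tensor category over $K$. For lattices $X$ and $Y$, let $X\bt Y\subseteq X_K\bt Y_K$ be the $R$-span of the homogeneous components of $\Y(w_1,1)w_2$ for $w_1\in X$, $w_2\in Y$. This is a $\ghat\otimes R$-submodule spanning $X_K\bt Y_K$. It is functorial in $X$ and $Y$, and it preserves surjections.

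\begin{propo}\label{prop:tensor}
Let $X$ and $Y$ be lattices.
\begin{enumerate}
\item $X\bt Y$ is a lattice. Lattices with Weyl flags are closed under $\bt$, and $\bt$ is exact in each variable on them. Moreover $H(V_\lambda\bt V_\mu)=L_\lambda\otimes L_\mu\otimes R$.
\item The unit, associativity, and braiding isomorphisms of $\mathcal{D}$ restrict to isomorphisms of lattices.
\item There is $e_Y:Y'\bt Y\rightarrow V_0$ such that $f\mapsto e_Y\circ(f\bt1)$ is a bijection $\Hom(X,Y')\rightarrow\Hom(X\bt Y,V_0)$ for all $X$.
\item $X\mapsto\overline{X}$ is a braided monoidal functor from lattices with Weyl flags to $KL^\kappa$, and $\overline{V_\lambda\bt V_\mu}\cong T^\kappa(\lambda,\mu)$.
\end{enumerate}
\end{propo}
\begin{proof}
(1) We use the counting argument familiar from $C_1$-cofiniteness \cite{Mi}. Put $M=X\bt Y$, and let $\pi(w_1\otimes w_2)\in\prod_dH(M)_d$ be the class of $\Y(w_1,1)w_2$. For $n\geq1$, the commutator and iterate formulas give
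\begin{align*}
\pi(w_1\otimes g(-n)w_2)&=-\sum_{k\geq0}\binom{-n}{k}\pi(g(k)w_1\otimes w_2),\\
\pi(g(-n)w_1\otimes w_2)&=-\sum_{k\geq0}(-1)^{n+k}\binom{-n}{k}\pi(w_1\otimes g(k)w_2).
\end{align*}
Let $X^0$ and $Y^0$ be finitely generated graded $R$-submodules which generate $X$ and $Y$ over $U(\ghat_-)$. Induction on total degree gives $\mathrm{Im}\,\pi=\pi(X^0\otimes Y^0)$. So each $H(M)_d$, and hence each $M_d$, is finitely generated, and $M$ is a lattice. The $L(0)$-commutator formula shows that $\mathrm{Im}\,\pi$ is $L(0)$-stable, hence graded. Therefore $\pi:X^0\otimes Y^0\rightarrow H(M)$ is surjective.

If $X$ and $Y$ have Weyl flags, choose $X^0\cong H(X)$ and $Y^0\cong H(Y)$. Then $X^0\otimes Y^0$ is free of the same rank as $H(M)$, so $\pi$ is an isomorphism. Thus $M$ is a quotient of the free module $U(\ghat_-)\otimes H(M)$. Both have the same graded rank, so $M$ is free. For a short exact sequence of lattices with Weyl flags, we can choose the submodules $X^0$ to form a short exact sequence. Then $\cdot\bt Y$ produces a complex of graded free modules which is exact after applying $H$, and hence is exact. The same argument applies in the second variable.

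(2) The unit isomorphism $V_0\bt X\cong X$ is given by the module vertex operator. The braiding preserves lattices because the skew-symmetry formula involves only $L(-1)$ and $e^{\pm\pi\ii L(0)}$.

For associativity, the Ward identities express all matrix coefficients in \eqref{assoc} in terms of $G_0$ and $G_1$. The recursions for these two series invert operators $n+\hbar\,\mathrm{ad}\,\Omega_{ij}$ with $n\geq1$, and only finitely many of these are singular near $\hbar=\kappa^{-1}$. So after multiplication by a power of $\epsilon$, both series converge locally uniformly for small $\epsilon$. We may therefore expand them in $\epsilon$ term by term.

Now $\Y(w,z)=z^{L(0)}\Y(z^{-L(0)}w,1)z^{-L(0)}$. On the degree $d$ subspace of a lattice, $z^{L(0)}$ is $z^d$ times an invertible matrix over $\C[\log z][[\epsilon]]$. Let $Z$ be a third lattice and $\phi$ a $K$-linear functional on a homogeneous subspace of $X_K\bt(Y_K\bt Z_K)$. By uniqueness of expansions in powers and logarithms, $\phi$ is $R$-valued on $X\bt(Y\bt Z)$ if and only if none of the functions
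\[
\phi\big(\Y(w_1,z_1)\Y(w_2,z_2)w_3\big),\qquad w_1\in X,\ w_2\in Y,\ w_3\in Z,
\]
has a pole at $\epsilon=0$. The same criterion with iterates describes the functionals which are $R$-valued on $(X\bt Y)\bt Z$. So \eqref{assoc} shows that $\mathcal{A}$ identifies the two lattices.

(3) The adjoint of an intertwining operator \cite[Section 5.5]{FHL}, evaluated at $1$, is obtained by transposing and applying the automorphism $e^{L(1)}e^{\pi\ii L(0)}$ of the $R$-module $X$. So it gives a natural bijection $\Hom(X\bt Y,Z')\cong\Hom(X\bt Z,Y')$. Take $Z=V_0=V_0'$ and apply Yoneda's lemma.

(4) Modulo $\epsilon$, $\Y$ becomes a surjective logarithmic intertwining operator. It induces surjections $\overline{X}\bt\overline{Y}\rightarrow\overline{X\bt Y}$ and $T^\kappa(\lambda,\mu)\rightarrow\overline{V_\lambda\bt V_\mu}$. The targets are free over $U(\ghat_-)$. By the argument for (1) and by Theorem \ref{thm:T}(2), the sources need no more homogeneous generators than the ranks of the targets. So both maps are isomorphisms. The associativity and braiding of $KL^\kappa$ are characterized by \eqref{assoc} and by skew-symmetry, so compatibility follows on setting $\epsilon=0$ in these identities.
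\end{proof}

From now on we suppress associativity isomorphisms. By \eqref{nabla} and Proposition \ref{prop:tensor}(1), the evaluation $\mathrm{ev}:L_\lambda^*\otimes L_\lambda\rightarrow\C$ induces a surjection $e_\lambda:V_{\lambda^*}\bt V_\lambda\rightarrow V_0$, which generates the $R$-module of such homomorphisms. Proposition \ref{prop:tensor}(3) and the braiding show that composition with $e_\lambda$ gives bijections
\begin{equation}\label{adj}
\Hom(X,\nabla_{\lambda^*})\cong\Hom(X\bt V_\lambda,V_0),\qquad\Hom(X,\nabla_\lambda)\cong\Hom(V_{\lambda^*}\bt X,V_0).
\end{equation}
Since $\kappa<0$, the lowest degree subspace of $V_\lambda\bt V_\mu$ is $L_{\lambda+\mu}\otimes R$. So the inclusion of the Cartan component $L_{\lambda+\mu}\subseteq L_\lambda\otimes L_\mu$ induces an embedding
\[
\iota_{\lambda,\mu}:V_{\lambda+\mu}\rightarrow V_\lambda\bt V_\mu
\]
whose cokernel has a Weyl flag. The following non-vanishing result is the key step.

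\begin{propo}\label{prop:positive}
For all dominant integral $\lambda$ and $\eta$,
\[
e_\lambda\circ(1\bt e_\eta\bt1)\circ(\iota_{\lambda^*,\eta^*}\bt\iota_{\eta,\lambda})\in R^\times e_{\eta+\lambda}.
\]
\end{propo}
\begin{proof}
Consider $m=(e_\eta\bt1)\circ\mathcal{A}\circ(1\bt\iota_{\eta,\lambda}):V_{\eta^*}\bt V_{\eta+\lambda}\rightarrow V_\lambda$. By \eqref{adj} and \eqref{nabla}, there are isomorphisms of free rank one $R$-modules
\[
\Hom(V_{\eta^*}\bt V_{\eta+\lambda},\nabla_\lambda)\cong\Hom(V_{\lambda^*}\bt V_{\eta^*},\nabla_{\lambda^*+\eta^*})\cong\Hom(V_{\lambda^*+\eta^*},\nabla_{\lambda^*+\eta^*}),
\]
the second being restriction along $\iota_{\lambda^*,\eta^*}$. Under \eqref{adj}, the image of $m$ corresponds to the composition in the statement. So it suffices to show that $m$ generates the first module.

Identify $S\in\End_\g(L_\eta\otimes L_\lambda)$ with $(\mathrm{ev}\otimes1)(1\otimes S)\in\Hom_\g(L_\eta^*\otimes L_\eta\otimes L_\lambda,L_\lambda)$. Put $s=-\hbar$, and let $a(s)$ be the scalar by which the endomorphism corresponding to $(\mathrm{ev}\otimes1)\mathcal{A}$ acts on the Cartan component. By \eqref{nabla}, $m$ is $a(s)$ times a generator. Thus the meromorphic function $a$ is regular at $s_0=-1/\kappa>0$, and we must show that $a(s_0)\neq0$.

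Right multiplication by $\Omega_{23}$ becomes $S\mapsto S\Omega$. Right multiplication by $\Omega_{12}$ becomes $S\mapsto-\Gamma(S)$, where
\[
\Gamma(S)=\sum_j(\gamma_j\otimes1)S(\gamma_j\otimes1).
\]
The map $\Gamma$ preserves Hermitian operators and positive semidefinite operators. The operator $\Omega$ is Hermitian and central in $\End_\g(L_\eta\otimes L_\lambda)$. By \eqref{KZ}, the function $S(z)$ corresponding to $(\mathrm{ev}\otimes1)G_1(z)$ satisfies
\[
S'=-s\left(\frac{S\Omega}{z}+\frac{\Gamma(S)}{1-z}\right),\qquad S(z)=(1-z)^{sc_\eta}\sum_{n\geq0}S_n(1-z)^n,\qquad S_0=1.
\]
The coefficients are determined by $\big(n+s(c_\eta-\Gamma)\big)S_n=s\sum_{k<n}S_k\Omega$. The eigenvalues of $c_\eta-\Gamma$ are eigenvalues of $\frac12C_{L_\eta^*\otimes L_\eta}$, so they are non-negative. Hence $S(z)$ is defined and holomorphic in $s$ throughout $\mathrm{Re}\,s>0$, including at rational $s$.

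Now let $s>0$ be real. Then $S(z)$ is Hermitian, and it is positive definite for $z$ near $1$. On any interval where it is positive definite,
\[
\frac{d}{dz}\big(S(z)z^{s\Omega}\big)=-\frac{s}{1-z}\,\Gamma(S(z))\,z^{s\Omega}\leq0.
\]
So $S(z)z^{s\Omega}$ can only increase as $z$ decreases, and positive definiteness cannot be lost. Therefore $S(z)z^{s\Omega}$ is positive definite and non-increasing on all of $(0,1)$. Let $y(z,s)>0$ be its eigenvalue on the Cartan component.

For irrational $s>0$, we have $(\mathrm{ev}\otimes1)G_1=(\mathrm{ev}\otimes1)\mathcal{A}\,z^{-s\Omega_{23}}(1+O(z))$. The largest eigenvalue of $\Omega$ on $L_\eta\otimes L_\lambda$ is $\langle\eta,\lambda\rangle$, and its eigenspace is the Cartan component. Multiplying by $z^{s\langle\eta,\lambda\rangle}$ and letting $z\to0$ gives
\[
a(s)=\lim_{z\to0}y(z,s)\geq y(1/2,s).
\]
Letting $s$ tend to $s_0$ through irrational values, we get $a(s_0)\geq y(1/2,s_0)>0$.
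\end{proof}

We also need affine analogues of the Steinberg module. Call an integral weight $\sigma$ \emph{special} if $\langle\sigma+\rho,\alpha\rangle\in\kappa\Z$ for all roots $\alpha$. Equivalently, $l_i$ divides $\langle\sigma+\rho,\alpha_i^\vee\rangle$ for all $i$. For example, $\sigma_0$ and $2\sigma_0+\rho$ are special. The next proof follows Jantzen's method \cite{Ja}.

\begin{propo}\label{prop:special}
If $\sigma$ is dominant and special, then $V^\kappa(\sigma)$ is irreducible and $V_\sigma$ is projective in $\mathcal{O}_R$.
\end{propo}
\begin{proof}
For dominant $\mu$, set $\chi(w\cdot\mu)=\det(w)[V^\kappa(\mu)]$, using the dot action of the Weyl group. Set $\chi=0$ on dot-singular weights. We claim that for dominant $\lambda$,
\begin{equation}\label{sum}
[\nabla_\lambda/V_\lambda]=\sum_{(\alpha,m,n)\in J(\lambda)}\chi(\lambda-n\alpha),
\end{equation}
where $J(\lambda)$ is the finite set of triples with $\alpha$ a root, $m,n\in\Z_{\geq1}$, and $\langle\lambda+\rho,\alpha\rangle+m\kappa=\frac n2\langle\alpha,\alpha\rangle$.

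Choose a homogeneous basis $\{y_j\}$ of $U(\ghat_-)$ consisting of weight vectors, and let $\tau$ be the Chevalley anti-involution of $\ghat$. For $U$ in category $\mathcal{O}$ of $\g$, define an endomorphism of $\Ind(U\otimes R)$ by $B_U(w)=\sum_jy_j\otimes\tau(y_j)w$. Here $w$ lies in degree $d$ above $U$, and the sum is over the $y_j$ of degree $d$. Let $\beta(U)$ be the formal character which records the order in $\epsilon$ of $\det B_U$ in each degree and weight. Since $B_U$ is natural in $U$, the character $\beta(U)$ is additive in exact sequences. Also, $\beta(L_\lambda)$ is the character of $\nabla_\lambda/V_\lambda$.

If $U$ is a Verma module $M(\mu)$, the Gram matrix of the contravariant form on the affine Verma module $\Ind U$ is the product of $B_U$ with the Gram matrix of $U$. Treating $\mu$ as a variable, we see that $\det B_U$ is the Kac-Kazhdan determinant \cite{KK} with the factors belonging to roots of $\g$ removed. The imaginary roots contribute units. The real root $\alpha+m\delta$ contributes the factors $\langle\mu+\rho,\alpha\rangle+m\hbar^{-1}-\frac n2\langle\alpha,\alpha\rangle$, $n\geq1$, with exponents given by the character of $\Ind M(\mu-n\alpha)$ shifted up in degree by $mn$. Such a factor has order one in $\epsilon$ if $(\alpha,m,n)\in J(\mu)$, and is otherwise a unit. Now \eqref{sum} follows from $[L_\lambda]=\sum_w\det(w)[M(w\cdot\lambda)]$.

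If $\lambda$ is special, write $\langle\lambda+\rho,\alpha\rangle=-M\kappa$ and $\langle\lambda+\rho,\alpha^\vee\rangle=A$ with $M,A\in\Z$. The condition defining $J(\lambda)$ becomes $m/M+n/A=1$. The involution $(m,n)\mapsto(M-m,A-n)$ replaces $\lambda-n\alpha$ by $s_\alpha\cdot(\lambda-n\alpha)$. So \eqref{sum} vanishes, and $V^\kappa(\lambda)$ is irreducible.

In general $\lambda-n\alpha=s_\alpha\cdot\lambda-m\kappa\alpha^\vee$ for $(\alpha,m,n)\in J(\lambda)$. So if $\lambda$ is not special, no weight in \eqref{sum} is special. The maximal submodule $(V_\lambda\cap\epsilon\nabla_\lambda)/\epsilon V_\lambda$ of $V^\kappa(\lambda)$ embeds in $\nabla_\lambda/V_\lambda$. By induction on $c_\lambda$, then, $V^\kappa(\lambda)$ has no composition factor with special highest weight. Thus $L^\kappa(\sigma)$ occurs in $V^\kappa(\lambda)$ only for $\lambda=\sigma$.

Now let $Z$ be a lattice. Let $Z_1$ and $Z_2$ be its projections to the $\sigma$-isotypic component of $Z_K$ and to the complementary component. Then $(Z_1\oplus Z_2)/Z$ is a finite-length quotient of both $Z_1$ and $Z_2$. By characters, $\overline{Z_1}$ and $\overline{Z_2}$ have no common composition factor, so $Z=Z_1\oplus Z_2$. Since $V_\sigma=\nabla_\sigma$, the lattice $Z_1$ is a direct sum of copies of $V_\sigma$. So every surjection from a lattice to $V_\sigma$ splits, and $V_\sigma$ is projective.
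\end{proof}

\section{Comparison with the quantum group}\label{sec:quantum}

We start from the equivalence at generic level, which is due to Drinfeld and Kazhdan-Lusztig. A proof in all Lie types is given in \cite{NT}.

\begin{theo}[\cite{KL,NT}]\label{thm:generic}
Let $\hbar\in\C\setminus\Q$. The category of finite-dimensional $\g$-modules, with the associator and braiding of Section \ref{sec:deform}, is braided tensor equivalent to the category of finite-dimensional weight modules for the quantum group at $e^{\pi\ii\hbar/r^\vee}$. The equivalence preserves the highest weights of simple modules.
\end{theo}

The sign convention for $\hbar$ in the KZ equation does not matter here, because inverting the quantum parameter only reverses the braiding.

Theorem \ref{thm:generic} also holds over an algebraic closure $\mathbb{K}$ of $K$. Indeed, consider the countable field of meromorphic functions generated over $\Q$ by $\hbar$, the functions $e^{\pi\ii a\hbar}$ with $a\in\Q$, and the matrix entries of the associators in rational bases. It embeds in $K$ by Laurent expansion, and in $\C$ by evaluation at any point outside a countable set. These embeddings are intertwined by a field isomorphism $\mathbb{K}\cong\C$, since both fields are algebraically closed and have the cardinality of the continuum.

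We thus get a braided monoidal functor $\E$ from lattices to modules for the quantum group $\mathbf{U}$ over $\mathbb{K}$ with parameter $e^{\pi\ii\hbar/r^\vee}\in R^\times$. It satisfies
\[
\Hom(X,Y)\otimes_R\mathbb{K}=\Hom_{\mathbf{U}}(\E X,\E Y).
\]
We write $f$ for $\E f$, and we identify $\E(X\bt Y)=\E X\otimes\E Y$ and $\E V_0=\mathbb{K}$.

Choose highest weight vectors $v_{\omega_i}\in\E V_{\omega_i}$. Iterating the maps $\iota$ embeds $V_\lambda$ in a product of modules $V_{\omega_i}$. Let $v_\lambda$ be the vector which maps to the product of the $v_{\omega_i}$, with $v_0=1$. This embedding has torsion-free cokernel by Proposition \ref{prop:tensor}(1), so it generates its rank one module of homomorphisms. Hence a change of order or bracketing changes $v_\lambda$ only by a unit. Let $\xi_\lambda\in\E V_{\lambda^*}$ be the lowest weight vector with $e_\lambda(\xi_\lambda\otimes v_\lambda)=1$. Then
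\begin{equation}\label{units}
\iota_{\eta,\lambda}(v_{\eta+\lambda})\in R^\times\,v_\eta\otimes v_\lambda,\qquad\iota_{\lambda^*,\eta^*}(\xi_{\lambda+\eta})\in R^\times\,\xi_\lambda\otimes\xi_\eta.
\end{equation}
The second relation follows from the first by evaluating Proposition \ref{prop:positive} on $\xi_{\lambda+\eta}\otimes v_{\eta+\lambda}$.

For a lattice $X$, define
\[
\Phi(X)=\mathrm{span}_R\big\{f(\xi_\lambda\otimes v_\mu)\ \big|\ \lambda,\mu\text{ dominant},\ f\in\Hom(V_{\lambda^*}\bt V_\mu,X)\big\}\subseteq\E X.
\]
This is functorial and graded by weights. Also $v_\lambda\in\Phi(V_\lambda)$, $\xi_\lambda\in\Phi(V_{\lambda^*})$, and $\Phi(V_0)=R$. By an \emph{$R$-form} of a $\mathbb{K}$-vector space we mean the $R$-span of a basis.

\begin{lemma}\label{lem:Phi}
Let $X$ and $Y$ be lattices.
\begin{enumerate}
\item $\Phi(X)\otimes\Phi(Y)\subseteq\Phi(X\bt Y)$.
\item $\Phi(X)$ is an $R$-form of $\E X$. For fixed $\beta$ and sufficiently dominant $\lambda$, evaluation at $\xi_\lambda\otimes v_{\lambda+\beta}$ is a bijection from $\Hom(V_{\lambda^*}\bt V_{\lambda+\beta},X)$ to the $\beta$-weight space of $\Phi(X)$.
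\item If $X\subseteq Y$ has torsion-free quotient, then $\Phi(X)=\Phi(Y)\cap\E X$.
\item $\Hom(V_0,X)$ is the set of $\mathbf{U}$-invariant vectors in $\Phi(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By triangularity of the $R$-matrix, either the braiding or its inverse sends $\xi_{\lambda'}\otimes v_\mu$ to a unit times $v_\mu\otimes\xi_{\lambda'}$. Together with \eqref{units}, this gives a homomorphism of lattices sending $\xi_{\lambda+\lambda'}\otimes v_{\mu+\mu'}$ to $\xi_\lambda\otimes v_\mu\otimes\xi_{\lambda'}\otimes v_{\mu'}$.

(2) The vector $\xi_\lambda\otimes v_{\lambda+\beta}$ generates $\E V_{\lambda^*}\otimes\E V_{\lambda+\beta}$. For sufficiently dominant $\lambda$, a $\mathbf{U}$-homomorphism can send it to any vector of weight $\beta$ in $\E X$ \cite[Section 23.3]{Lu1}. So evaluation is injective, and its image is eventually an $R$-form of the weight space. These images increase with $\lambda$, since $(1\bt e_\eta\bt1)\circ(\iota_{\lambda^*,\eta^*}\bt\iota_{\eta,\mu})$ sends $\xi_{\lambda+\eta}\otimes v_{\eta+\mu}$ to a unit times $\xi_\lambda\otimes v_\mu$. By (1), the nondegenerate pairing $e_X$ is $R$-valued on $\Phi(X')\otimes\Phi(X)$. As $\Phi(X')$ contains an $R$-form, $\Phi(X)$ is contained in one. So the images stabilize.

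(3) Suppose $f(\xi_\lambda\otimes v_\mu)\in\E X$, where $f$ has target $Y$. The composition of $f$ with $Y\rightarrow Y/X$ kills a generator and is therefore zero. So $f$ factors through $X$.

(4) If $x=f(\xi_\lambda\otimes v_\lambda)$ is invariant, then $f=x\circ e_\lambda$ over $\mathbb{K}$. Thus $f$ kills the kernel of the surjection $e_\lambda$, and it factors through $V_0$. The converse is clear.
\end{proof}

Call a dominant weight $\sigma$ \emph{good} if $V^\kappa(\sigma)$ is irreducible. Good weights are closed under $\sigma\mapsto\sigma^*$, and they include the minuscule weights and the dominant special weights.

\begin{lemma}\label{lem:perfect}
If $\sigma$ is good, then $e_\sigma:\Phi(V_{\sigma^*})\otimes\Phi(V_\sigma)\rightarrow R$ is a perfect pairing.
\end{lemma}
\begin{proof}
For a lattice $X$, let $\Psi(X)\subseteq(\E X)^*$ be the image of $\Phi(X')$ under $e_X$. Set $\Lambda(X)=\bigoplus_\nu\Hom(X,\nabla_\nu)$. For $a:V_\lambda\bt X\rightarrow\nabla_\nu$, let $\psi_a(x)$ be the coefficient of $v_\nu$ in $a(v_\lambda\otimes x)$. By Proposition \ref{prop:tensor}(3), \eqref{adj}, and Lemma \ref{lem:Phi}(2), the rule $a\mapsto\psi_a$ maps $\Lambda(V_\lambda\bt X)$ into $\Psi(X)$. This map is bijective for sufficiently dominant $\lambda$.

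We claim that if $X$ and $Y$ have Weyl flags, then
\begin{equation}\label{Psi}
\Psi(X)\otimes\Psi(Y)=\Psi(X\bt Y).
\end{equation}
The inclusion $\subseteq$ follows from Lemma \ref{lem:Phi}(1) and the map $Y'\bt X'\rightarrow(X\bt Y)'$ induced by $e_Y\circ(1\bt e_X\bt1)$. So it suffices to find bases of the two sides related by a matrix of determinant $1$.

Take $\lambda$ sufficiently dominant, and choose a Weyl flag $\{M_j\}$ of $M=V_\lambda\bt X$, with $M_j/M_{j-1}=V_{\nu_j}$. Each $\nu_j-\lambda$ is a weight of $\E X$, so the $\nu_j$ are also sufficiently dominant. By exactness of $\Lambda$, there is a basis of $\Lambda(M)$ consisting of maps $a_j:M\rightarrow\nabla_{\nu_j}$ which kill $M_{j-1}$ and induce the inclusion on $M_j/M_{j-1}$. Choose bases $\{b_{jk}\}_k$ of $\Lambda(V_{\nu_j}\bt Y)$, with each element in a single summand. Then the $\psi_{a_j}\otimes\psi_{b_{jk}}$ are a basis of the left side of \eqref{Psi}.

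Put $d_{jk}=b_{jk}\circ(a_j\bt1)\in\Lambda(M\bt Y)\otimes_RK$. This map kills $M_{j-1}\bt Y$ and induces $b_{jk}$ on the next quotient $V_{\nu_j}\bt Y$. By exactness of $\bt$ and $\Lambda$, the $d_{jk}$ differ from an $R$-basis of $\Lambda(M\bt Y)\cong\Psi(X\bt Y)$ by a unitriangular matrix over $K$. On the other hand, for $x$ of weight $\beta$, the value $\psi_{d_{jk}}(x\otimes y)$ vanishes unless $\beta\leq\nu_j-\lambda$. It equals $\psi_{a_j}(x)\psi_{b_{jk}}(y)$ when $\beta=\nu_j-\lambda$. So the $\psi_{d_{jk}}$ also differ from the $\psi_{a_j}\otimes\psi_{b_{jk}}$ by a unitriangular matrix; this is the triangularity of the fusion operator of \cite{EV}. This proves \eqref{Psi}.

Now let $\{x_i\}$ and $\{y_j\}$ be bases of $\Phi(V_{\sigma^*})$ and $\Phi(V_\sigma)$. Since $V_\sigma'=V_{\sigma^*}$, the functionals $e_\sigma(x_i\otimes\cdot)$ span $\Psi(V_\sigma)$. Likewise the $e_{\sigma^*}(y_j\otimes\cdot)$ span $\Psi(V_{\sigma^*})$. Taking $\lambda=\nu=0$ above shows that $e_\sigma\in\Psi(V_{\sigma^*}\bt V_\sigma)$. So by \eqref{Psi} there are $c_{ji}\in R$ with
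\[
e_\sigma(x_k\otimes y_l)=\sum_{i,j}e_{\sigma^*}(y_j\otimes x_k)\,c_{ji}\,e_\sigma(x_i\otimes y_l).
\]
The matrix of $e_\sigma$ is invertible over $K$. Cancelling it shows that the matrix of $e_{\sigma^*}$ is invertible over $R$. Now exchange $\sigma$ and $\sigma^*$.
\end{proof}

Let $\mathcal{C}_R$ be the category of weight modules for Lusztig's form $\mathbf{U}_R$ which are finitely generated over $R$. Its objects killed by $\epsilon$ form $\mathcal{C}_\zeta$.

\begin{lemma}\label{lem:stable}
After rescaling the generators by $(E_i,F_i)\mapsto(c_i^{-1}E_i,c_iF_i)$ for suitable $c_i\in\mathbb{K}^\times$, every $\Phi(X)$ is stable under all $E_i^{(n)}$ and $F_i^{(n)}$. Thus $\Phi$ takes values in $\mathcal{C}_R$.
\end{lemma}
\begin{proof}
Such a rescaling is a Hopf algebra automorphism which preserves the $R$-matrix. Take the special weight $\sigma=2\sigma_0+\rho$, so that $\langle\sigma,\alpha_i^\vee\rangle=2l_i-1$. Choose $c_i$ so that $F_iv_\sigma$ generates the rank one weight space of $\Phi(V_\sigma)$ of weight $\sigma-\alpha_i$. Up to a unit, $e_\sigma(E_i\xi_\sigma\otimes F_iv_\sigma)$ is the quantum integer $[2l_i-1]_i$, which is $\pm1$ modulo $\epsilon$. So $E_i\xi_\sigma\in\Phi(V_{\sigma^*})$ by Lemma \ref{lem:perfect}.

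Write $\sigma=\eta+\omega_i$. Contracting $\iota_{\eta,\omega_i}(F_iv_\sigma)$ on the left with $\xi_\eta$, by means of $e_\eta$, gives a unit times $F_iv_{\omega_i}$. Hence $F_iv_{\omega_i}\in\Phi(V_{\omega_i})$. Similarly, contracting $\iota_{\omega_i^*,\eta^*}(E_i\xi_\sigma)$ on the right with $v_\eta$ shows that $E_i\xi_{\omega_i}\in\Phi(V_{\omega_i^*})$.

Now embed $V_\mu$ in a product of modules $V_{\omega_j}$. By the coproduct formula for divided powers, the image of $F_i^{(n)}v_\mu$ is an $R$-linear combination of tensor products of the vectors $v_{\omega_j}$ and $F_iv_{\omega_i}$. So $F_i^{(n)}v_\mu\in\Phi(V_\mu)$ by Lemma \ref{lem:Phi}(1) and (3). In the same way, \eqref{units} gives $E_i^{(n)}\xi_\lambda\in\Phi(V_{\lambda^*})$. Finally, $F_i^{(n)}(\xi_\lambda\otimes v_\mu)$ and $E_i^{(n)}(\xi_\lambda\otimes v_\mu)$ are unit multiples of $\xi_\lambda\otimes F_i^{(n)}v_\mu$ and $E_i^{(n)}\xi_\lambda\otimes v_\mu$. These lie in $\Phi(V_{\lambda^*}\bt V_\mu)$, so the lemma follows by functoriality.
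\end{proof}

\begin{theo}\label{thm:R}
The functor $\Phi$ extends to an $R$-linear equivalence $\mathcal{O}_R\rightarrow\mathcal{C}_R$. Moreover $\Phi(X\bt Y)=\Phi(X)\otimes\Phi(Y)$ for all lattices $X$ and $Y$, and $\Phi(V_\lambda)=\mathbf{U}_Rv_\lambda$.
\end{theo}
\begin{proof}
Let $\sigma$ be good. By Lemmas \ref{lem:perfect} and \ref{lem:Phi}(1), the invariant vector dual to $e_\sigma$ lies in $\Phi(V_\sigma\bt V_{\sigma^*})$. By Lemma \ref{lem:Phi}(4), it defines a coevaluation $V_0\rightarrow V_\sigma\bt V_{\sigma^*}$. Hence
\begin{equation}\label{rigid}
\Hom(V_{\sigma^*}\bt X,Z)\cong\Hom(X,V_\sigma\bt Z)
\end{equation}
for lattices $X$ and $Z$, compatibly with the corresponding adjunction in $\mathcal{C}_R$. Contraction with any vector of $\Phi(V_{\sigma^*})$ maps $\Phi(V_\sigma\bt Z)$ into $\Phi(Z)$. So Lemma \ref{lem:perfect} also gives $\Phi(V_\sigma\bt Z)=\Phi(V_\sigma)\otimes\Phi(Z)$.

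Call a product $Q$ of modules $V_\sigma$ with good weights a \emph{good product}. By induction on the number of factors, starting from Lemma \ref{lem:Phi}(4), we get
\begin{equation}\label{ff}
\Phi(Q\bt Z)=\Phi(Q)\otimes\Phi(Z),\qquad\Hom(Q,Z)=\Hom_{\mathcal{C}_R}(\Phi Q,\Phi Z)
\end{equation}
for all good products $Q$ and all lattices $Z$.

Let $\mathcal{P}$ consist of the direct summands of finite direct sums of modules $Q\bt V_{\sigma_0}$, with $Q$ a good product. Then \eqref{ff} holds for all objects of $\mathcal{P}$. They are projective in $\mathcal{O}_R$ by Proposition \ref{prop:special} and \eqref{rigid}, because $\bt$ preserves surjections. Next, $\overline{\Phi(V_{\sigma_0})}$ has the character of $\mathrm{St}$, so it is isomorphic to $\mathrm{St}$. Thus for $P\in\mathcal{P}$, the $R$-free module $\Phi(P)$ has projective reduction. It therefore has no non-split extensions by finite-length modules, and since $R$ is complete, it is projective in $\mathcal{C}_R$.

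We show that $\Phi(\mathcal{P})$ generates $\mathcal{C}_R$. Let $L\in\mathcal{C}_\zeta$ be simple, and let $\nu$ be the highest weight of a simple submodule of the injective module $L\otimes\mathrm{St}^*$. The sum of $L_{2\sigma_0+\rho}$ and the minuscule modules is a faithful self-dual representation of the simply connected group of $\g$, so $L_\nu$ occurs in one of its tensor powers. Hence for some good product $Q$, the module $\overline{\Phi(Q)}$ has a composition factor of highest weight $\nu$. Therefore
\[
\Hom(\overline{\Phi(Q)}\otimes\mathrm{St},L)=\Hom(\overline{\Phi(Q)},L\otimes\mathrm{St}^*)\neq0.
\]
By Nakayama's lemma, every object of $\mathcal{C}_R$ is a quotient of some $\Phi(P)$. By \eqref{ff}, $\Phi$ is then an equivalence from $\mathcal{P}$ to the category of all projectives in $\mathcal{C}_R$.

We show next that $\mathcal{P}$ generates $\mathcal{O}_R$. Identify the Grothendieck groups of $KL^\kappa$ and $\mathcal{C}_\zeta$ by $[V^\kappa(\nu)]\mapsto[\overline{\Phi(V_\nu)}]=[\Delta(\nu)]$. For $P\in\mathcal{P}$, the additive functions $\dim\Hom(P,\cdot)$ and $\dim\Hom(\Phi P,\cdot)$ agree under this identification, since on the class indexed by $\nu$ both equal the rank of $\Hom(P,V_\nu)$. The functions of the second kind separate classes, because the $\Phi(P)$ include the projective covers of all simple objects. So every simple object of $KL^\kappa$ is a quotient of some $P\in\mathcal{P}$. By Nakayama's lemma, so is every object of $\mathcal{O}_R$.

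Both abelian categories thus have enough projectives, and $\Phi$ identifies their projectives. So $\Phi|_{\mathcal{P}}$ extends to an equivalence, which agrees with $\Phi$ on all lattices by \eqref{ff}. Given lattices $X$ and $Y$, choose a surjection $P\rightarrow X$ with $P\in\mathcal{P}$. Then $\Phi(P)\otimes\Phi(Y)=\Phi(P\bt Y)$ surjects onto $\Phi(X\bt Y)$, so $\Phi(X\bt Y)=\Phi(X)\otimes\Phi(Y)$.

Finally, $\mathbf{U}_Rv_\lambda=\Phi(Z)$ for some submodule $Z\subseteq V_\lambda$. If $Z\neq V_\lambda$, then the lowest degree subspace of $Z$ lies in $L_\lambda\otimes\epsilon R$, so $Z\subseteq\epsilon\nabla_\lambda$ and $\epsilon^{-1}v_\lambda\in\Phi(\nabla_\lambda)$. This is impossible, since $e_\lambda(\xi_\lambda\otimes\Phi(\nabla_\lambda))\subseteq R$ by \eqref{adj} and Lemma \ref{lem:Phi}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KL}]
Restricting Theorem \ref{thm:R} to objects killed by $\epsilon$ gives an equivalence $\overline{\Phi}:KL^\kappa\rightarrow\mathcal{C}_\zeta$. By Proposition \ref{prop:tensor}(4),
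\begin{equation}\label{objects}
\overline{\Phi}(V^\kappa(\lambda))\cong\Delta(\lambda),\qquad\overline{\Phi}(T^\kappa(\lambda,\mu))\cong\Delta(\lambda)\otimes\Delta(\mu).
\end{equation}
Objects of $\mathcal{P}$ have Weyl flags and are closed under $\bt$. Their reductions are projective generators of $KL^\kappa$, and all morphisms between these reductions lift to $\mathcal{P}$. So Theorem \ref{thm:R} and Proposition \ref{prop:tensor}(4) give natural isomorphisms $\overline{\Phi}(W_1)\otimes\overline{\Phi}(W_2)\cong\overline{\Phi}(W_1\bt W_2)$ on these reductions, compatible with associativity and braiding. Both sides are right exact in each variable, so the isomorphisms and the compatibilities extend to all of $KL^\kappa$. Compatibility with units is automatic for an equivalence.
\end{proof}

\section{Fusion rules and obstructions}\label{sec:main}

We now combine the duality of Section \ref{sec:construction} with the equivalence of Section \ref{sec:quantum}.

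\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\kappa\notin\Q$, then Theorem \ref{thm:window} applies with $b=0$. Also $\zeta$ is not a root of unity, so $\mathcal{C}_\zeta$ is semisimple with the classical tensor product multiplicities. The theorem follows in this case.

Now let $\kappa\in\Q$. By \eqref{VI} and Theorem \ref{thm:T}(1), intertwining operators $\Y$ correspond to homomorphisms
\[
\varphi:T^\kappa(\lambda_1,\lambda_2)\rightarrow V^\kappa(\lambda_3).
\]
The image of $\varphi$ meets the generating subspace $L_{\lambda_3}$ in $\mathrm{Im}\,\Y_{\mathrm{top}}$. So $\Y_{\mathrm{top}}\neq0$ exactly when $\varphi$ is surjective. For $\kappa<0$, part (1) now follows from \eqref{objects}.

For $\kappa>0$, apply $\D$ and then twist by the Chevalley involution of $\g$, which exchanges $L_\lambda$ and $L_\lambda^*$. By Theorems \ref{thm:AS} and \ref{thm:T}(3), the maps $\varphi$ correspond bijectively to homomorphisms
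\[
\varphi^\dagger:V^{-\kappa}(\lambda_3)\rightarrow T^{-\kappa}(\lambda_1,\lambda_2).
\]
The kernel of a surjective $\varphi$ has a Weyl flag, and short exact sequences correspond under $\D$. So $\varphi$ is surjective if and only if $\varphi^\dagger$ is injective and its cokernel has a Weyl flag. Part (2) follows from \eqref{objects} at shifted level $-\kappa$ and the equivalence $\mathcal{C}_{\zeta^{-1}}\simeq\mathcal{C}_\zeta$.
\end{proof}

Theorem \ref{thm:main} describes both the source and the kernel of the map $\Y\mapsto\Y_{\mathrm{top}}$. It therefore determines the rank of this map, and in particular when the conclusion of \cite[Theorem 4.1]{Mc1} holds for three generalized Verma modules. The map need not be surjective \cite[Section 8]{MY1}, but the next result shows that its kernel is always at least as large as its cokernel.

\begin{coro}
For every $\kappa\neq0$,
\[
\mathcal{N}^{V^\kappa(\lambda_3)}_{V^\kappa(\lambda_1)\,V^\kappa(\lambda_2)}\geq\dim\Hom_\g(L_{\lambda_1}\otimes L_{\lambda_2},L_{\lambda_3}).
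\]
For rational $\kappa$, the fusion rule depends on $\kappa$ only through its sign and the order of $\zeta$.
\end{coro}
\begin{proof}
Weyl modules and their tensor products are defined over $\Z[v,v^{-1}]$. So each homomorphism space in Theorem \ref{thm:main} is the solution space at $v=\zeta$ of a linear system over this ring. Its dimension is at least the generic dimension, and it is unchanged by Galois conjugation of $\zeta$.
\end{proof}

\section{The case \texorpdfstring{$\g=\mathfrak{sl}_2$}{g=sl(2)}}\label{sec:sl2}

We finish by evaluating Theorem \ref{thm:main} for $\mathfrak{sl}_2$, identifying dominant weights with $\N$. In this case the tensor categories themselves were already understood \cite{KL,MY2}. Let $\kappa=\ell+2$ be a non-zero rational number, and let $u$ be the numerator of $|\kappa|$. For $0\leq i,j<u$, set
\[
S(i,j)=\big\{k\in\Z\ \big|\ |i-j|<k<\min(i+j,\,2u-i-j),\ \ i+j+k\text{ odd}\big\}.
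\]

\begin{theo}\label{thm:sl2}
Let $p,q,r\in\N$, and write $p+1=au+i$ and $q+1=bu+j$ with $0\leq i,j<u$. Then
\[
\mathcal{N}^{V^\kappa(r)}_{V^\kappa(p)\,V^\kappa(q)}=\dim\Hom_{\mathfrak{sl}_2}(L_p\otimes L_q,L_r)+\delta,
\]
where
\[
\delta=\begin{cases}
1&\text{if $\kappa>0$ and $(a+b)u-r-1\in S(i,j)$},\\
1&\text{if $\kappa<0$ and $(a+b+2)u-r-1\in S(i,j)$},\\
0&\text{otherwise.}
\end{cases}
\]
\end{theo}
\begin{proof}
The order of $\zeta^2$ is $u$. Put $D(a,i)=\Delta(au+i-1)$. We use the following standard facts; see \cite[Chapter 11]{CP}. Projective modules are tilting, and $D(a,0)$ is projective. For $0<i<u$, the module $D(0,i)$ is simple. The module $D(a+1,u-i)$ has length two, its socle is the head of $D(a,i)$, and it is the kernel of a projective cover of $D(a,i)$. Finally, for $0<i,j<u$, the product $D(0,i)\otimes D(0,j)$ is the direct sum of $\bigoplus_{k\in S(i,j)}D(0,k)$ and a projective module.

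For $M\in\mathcal{C}_\zeta$, let $m(M)$ be the coefficient of $[\Delta(r)]$ in $[M]$. Set $\delta(M)=\dim\Hom(\Delta(r),M)-m(M)$ if $\kappa>0$, and $\delta(M)=\dim\Hom(M,\Delta(r))-m(M)$ if $\kappa<0$. This function is additive on direct sums. It vanishes on projective modules, since they are tilting and $\Delta(r)$ has the same composition factors as its dual. By Theorem \ref{thm:main}, we must compute $\delta(D(a,i)\otimes D(b,j))$.

If $ij=0$, the product is projective and $S(i,j)$ is empty. Otherwise, note that syzygies commute with tensor products up to projective summands, and that $S(u-i,j)=S(i,u-j)=u-S(i,j)$. Induction on $a+b$ then shows that
\[
D(a,i)\otimes D(b,j)\cong\bigoplus_{k\in S(i,j)}D(a+b,k)
\]
up to projective summands. The only non-zero homomorphisms between distinct Weyl modules are the maps $D(c,k)\rightarrow D(c+1,u-k)$ with $0<k<u$, each unique up to a scalar. So $\delta(D(c,k))=1$ when $\kappa>0$ and $r+1=cu-k$, or when $\kappa<0$ and $r+1=(c+2)u-k$. It is $0$ in all other cases.
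\end{proof}

\begin{exam}
Take $\ell=0$ and $p=q=r=2$. Then $u=2$ and $a=b=i=j=1$, so the fusion rule is $2$, although $L_2$ occurs only once in $L_2\otimes L_2$. On the quantum side $[2]=0$, so both $Fv\otimes v$ and $v\otimes Fv$ are highest weight vectors in $\Delta(2)\otimes\Delta(2)$, where $v$ generates $\Delta(2)$. In particular there is a non-zero intertwining operator of this type with $\Y_{\mathrm{top}}=0$.
\end{exam}

\end{document}
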